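# Optimal Relaxation Time for Sampling Edge Colorings of General Graphs with $\Delta+O(\sqrt\Delta)$ Colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of generating a random proper $q$-edge-coloring of a simple graph with $n$ vertices and maximum degree $\Delta$. A coloring exists when $q\ge\Delta+1$, but the known polynomial-time samplers for general graphs need about $2\Delta$ colors, below which the Glauber dynamics can be disconnected. We prove that $\Delta+O(\sqrt\Delta)$ colors suffice. In this range the chain that flips one alternating path per step has relaxation time $q^{O(1)}n$, and the Wang–Swendsen–Kotecký dynamics has relaxation time $q^{O(1)}$. This gives an FPRAS with no assumption on the girth or on how $\Delta$ compares with $n$. The proof applies Bochner's method to the sum of the single-edge generator and a high power of the Kempe generator.

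## 1 Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree $\Delta\ge1$. Write $\Omega$ for the set of its proper edge colorings with colors from $[q]$, and $\mu$ for the uniform distribution on $\Omega$. By Vizing's theorem [Viz64], $\Omega$ is nonempty when $q\ge\Delta+1$. We ask how many more colors are needed to sample from $\mu$, and to estimate $|\Omega|$, in polynomial time.

Most work on this question concerns the Glauber dynamics, which recolors one edge per step. Abdolazimi, Liu, and Oveis Gharan [ALO21] proved rapid mixing with $(10/3+o(1))\Delta$ colors, and Wang, Zhang, and Zhang [WZZ24] with $(2+o(1))\Delta$ colors. Haqi [Haq26] reached $2\Delta+3$. Mizgerd's proof of Jerrum's conjecture [Miz26], applied to the line graph, gives $2\Delta$. The Glauber dynamics can go no further, since it need not be ergodic when $q=2\Delta-1$ (see [DKLP25]).

On trees the situation is much better. There the Glauber dynamics mixes in polynomial time for $q\ge\Delta+1$ [DHP20], and Carlson, Chen, Feng, and Vigoda [CCFV25] proved that its relaxation time is $O_{\Delta,q}(n)$ for $q\ge\Delta+2$. They asked whether general graphs admit an efficient algorithm for $q\ge\Delta+2$, or whether approximate counting is hard in that region. To our knowledge, no polynomial-time sampler for general graphs was known with $(2-\delta)\Delta$ colors, for any $\delta>0$.

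We give an algorithm for all but the first $O(\sqrt\Delta)$ values of $q$ in that region. For a pair $\alpha$ of colors, the edges with colors in $\alpha$ form disjoint paths and even cycles. To *flip* one of these components is to interchange the two colors on it. One step of the *Kempe path dynamics* picks a vertex $v$ and a pair $\alpha$ uniformly at random. If $v$ is an endpoint of an $\alpha$-colored path, that path is flipped with probability $1/2$.

**Theorem 1.** *There is an absolute constant $C$ such that, for every simple graph with $n$ vertices and maximum degree $\Delta$ and every $q\ge\Delta+C\sqrt\Delta$, the Kempe path dynamics is ergodic and has relaxation time at most $q^Cn$.*

The dependence on $n$ is optimal, because a given edge changes color with probability at most $2/(nq)$ per step.

The *Wang–Swendsen–Kotecký (WSK) dynamics* [WSK90] picks a uniformly random pair $\alpha$ and flips every $\alpha$-colored component independently with probability $1/2$. Its relaxation time does not grow with $n$.

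**Theorem 2.** *Under the hypothesis of Theorem 1, the WSK dynamics has relaxation time $q^{O(1)}$.*

**Theorem 3.** *Under the hypothesis of Theorem 1, one can sample from $\mu$ within total variation distance $\varepsilon$ in expected time $q^{O(1)}n(n+\log(1/\varepsilon))$, and there is an FPRAS for $|\Omega|$.*

Jerrum's algorithm [Jer95] covers $q>4\Delta$, so these problems are solvable in time polynomial in $n$ even when $\Delta$ grows with $n$. We do not reach $q=\Delta+2$, and we make no attempt to optimize $C$. The scale $\sqrt\Delta$ has a simple meaning. Call a color *spare* for an edge if it is missing at both endpoints. On the $\Delta$-regular tree an edge has $(q-\Delta)^2/(q-1)$ spare colors on average. So when $q-\Delta\ll\sqrt\Delta$, almost no edge can be recolored by itself.

Here is the idea of the proof. Bochner's method bounds the spectral gap of an operator by comparing it with its square. Haqi [Haq26] did this for the single-edge generator $L$ and obtained a positive "curvature" term at every edge with enough spare colors. When $q-\Delta\ge C\sqrt\Delta$, a typical edge has many spare colors, but there are colorings in which no edge has any.

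Kempe flips repair such a shortage from any starting coloring, essentially because a path has only two ends. It is therefore natural to add the Kempe generator $K$ to $L$. The difficulty is that long paths interfere with single-edge moves, and we can control this interference only with a polynomial loss in $q$.

Our main idea is to add a high power $(K/\Lambda)^p$ instead. A shortage that single-edge moves cannot fix involves polynomially many colors at once, so functions concentrated on it lie high in the spectrum of $K$. There $(K/\Lambda)^p$ is at least of constant order, which is enough for the repair. Low in the spectrum it is polynomially small with an exponent of our choice, which absorbs the polynomial loss.

Section 3 states the main lemmas and deduces the three theorems. Sections 4–7 prove the lemmas.

**Related works.** The discrete Bochner method was developed by Boudou, Caputo, Dai Pra, and Posta [BCDP06], and was applied to colorings by Chen and Liu [CL26]. Our expansion of $\|Lf\|^2$ is Haqi's. From Mizgerd [Miz26] we take the idea of squaring a Kempe generator and using that disjoint color pairs commute. We also use his Fourier expansion over two-colored components, and his device of splitting a component by recoloring one of its sites. Our "links" are Vizing fans with two edges.

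Chen, Wang, Zhang, and Zhang [CWZZ25] study correlation decay for edge colorings with $3\Delta$ colors. De Meyer, Kardoš, Lagoutte, and Perarnau [DKLP25] give a randomized algorithmic version of Vizing's theorem as a step toward sampling. See [Wan26] for further results on trees, and [WYZ26] for the WSK dynamics on vertex colorings.

## 2 Preliminaries

For $\sigma\in\Omega$, let $H_v=H_v(\sigma)$ be the set of colors missing at $v$. Inner products and norms are those of $L^2(\mu)$, and $\mu[f]$ denotes expectation.

Throughout, we set
$$s=\lceil 10^5\sqrt q\,\rceil,\qquad \kappa=e^{10},\qquad \Lambda=q^{13/12},\qquad t_*=\frac{3\ln q+1}{q}.$$
We assume that $q$ exceeds a sufficiently large absolute constant and that every degree is at most $q-s-2$. Both follow from $q\ge\Delta+C\sqrt\Delta$ when $C$ is large. All constants in $O(\cdot)$ are absolute.

### 2.1 Markov chain fundamentals

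The transition matrices $\mathsf P$ of both chains are symmetric and positive semidefinite. The relaxation time $T_{\rm rel}$ is thus the least $T$ such that $\operatorname{Var}f\le T\langle f,(I-\mathsf P)f\rangle$ for all $f$. After $T_{\rm rel}\ln(|\Omega|/\varepsilon)$ steps the chain is within total variation distance $\varepsilon$ of $\mu$ [LP17, Theorem 12.4].

We use the *Bochner criterion*, which is immediate from the spectral theorem. Let $B$ be positive semidefinite, with only the constants in its kernel. If $\|Bf\|^2\ge\gamma\langle f,Bf\rangle$ for all $f$, then $\gamma\operatorname{Var}f\le\langle f,Bf\rangle$ for all $f$.

### 2.2 Kempe operators

An *$\alpha$-path* is a component of the $\alpha$-colored subgraph that is a path with at least one edge. We write $\tau_P$ for the flip of $P$. The *$\alpha$-cube* of $\sigma$ consists of the colorings obtained by flipping any set of its $\alpha$-paths. Let $Q_\alpha f$ be $f$ minus its average over the $\alpha$-cube. This is an orthogonal projection. Put
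$$K=\sum_\alpha Q_\alpha,\qquad K_a=\sum_{\alpha\ni a}Q_\alpha,\qquad K_{\bar\alpha}=\sum_{\beta\cap\alpha=\varnothing}Q_\beta .$$

For an edge $e$ and $\alpha=\{a,b\}$ with $a<b$, define
$$D_{e,\alpha}f(\sigma)=\begin{cases}f(\sigma^{e\leftarrow b})-f(\sigma)&\text{if }\sigma(e)=a\text{ and }b\text{ is spare for }e,\\0&\text{otherwise.}\end{cases}$$
Let $L_\alpha=\sum_eD_{e,\alpha}^*D_{e,\alpha}$, and define $L$, $L_a$ and $L_{\bar\alpha}$ as the corresponding sums. Then $L$ generates the chain in which every single-edge recoloring has rate one. Its Dirichlet form is
$$\mathcal E(f)=\langle f,Lf\rangle=\sum_{e,\alpha}\|D_{e,\alpha}f\|^2 .$$

If $\alpha\cap\beta=\varnothing$, then flips in the colors $\alpha$ do not affect the $\beta$-colored edges. Hence $Q_\alpha$, $L_\alpha$ and $D_{e,\alpha}$ all commute with $Q_\beta$ and $L_\beta$.

Expanding the squares gives
$$\sum_\alpha\langle Q_\alpha f,K_{\bar\alpha}Q_\alpha f\rangle=\|Kf\|^2+\langle f,Kf\rangle-\sum_a\|K_af\|^2\le\|Kf\|^2+\langle f,Kf\rangle. \tag{1}$$

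## 3 Relaxation time analysis

All three theorems follow from one Poincaré inequality.

**Theorem 4.** *For all $f:\Omega\to\mathbb R$, we have $\operatorname{Var}f\le q^{O(1)}\big(\mathcal E(f)+\langle f,Kf\rangle\big)$.*

### 3.1 Proof overview for Theorems 1 and 4

Fix a pair $\alpha$ and distinct vertices $u,v$. When they form an edge $e$, we fix one ordering of its endpoints once and for all. We first say what it means for the colors in $\mathcal C=[q]\setminus\alpha$ to be well behaved near $u$ and $v$.

A *marking* $T$ of $\sigma$ chooses, at every vertex $x$, a set $T_x\subseteq H_x\cap\mathcal C$ of size $s$. Markings let us treat all degrees alike. Put
$$r=|H_u\cap H_v\cap\mathcal C|,\qquad X_d=|\{w\in N(u)\setminus\{v\}:d\in T_w\}| .$$
Call a color $d$ *light* if $X_d\le\kappa s$.

**Definition 5.** A *link* is a pair $(c,d)$ such that $c\in T_u\setminus H_v$, the color $d\in T_v$ is light, and $u$ has an edge $uw$ of color $d$ with $c\in T_w$. The marked coloring is *good* if $r\ge4$ or there are at least $100\kappa s$ links. Let $\theta_{\alpha,uv}(\sigma)$ be the probability that $(\sigma,T)$ is not good when $T$ is a uniformly random marking.

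Given a link, recoloring $uw$ with $c$ makes $d$ spare for $uv$. Our first lemma says that Kempe flips produce good colorings from any start.

**Lemma 6.** *We have $e^{-t_*K_{\bar\alpha}}\theta_{\alpha,uv}\le\exp(-q^{1/11})$ at every coloring.*

Events of this kind are nearly invisible to functions low in the spectrum of $K_{\bar\alpha}$.

**Lemma 7.** *Suppose that $\theta:\Omega\to[0,1]$ satisfies $e^{-t_*K_{\bar\alpha}}\theta\le q^3\exp(-q^{1/11})$ everywhere. Then for every function $g$ and every $j\ge1$,*
$$\mu[\theta g^2]\le\tfrac1{10}\|g\|^2+2\big\langle g,(K_{\bar\alpha}/\Lambda)^jg\big\rangle .$$

*Proof.* Let $R=e^{-t_*K_{\bar\alpha}}$, which is a symmetric Markov operator. Write $g=g_1+g_2$, where $g_1$ is the projection of $g$ onto the eigenspaces of $K_{\bar\alpha}$ with eigenvalue at most $\Lambda$. Then $g_1=Rh$ with $\|h\|\le e^{t_*\Lambda}\|g\|$. By Jensen's inequality,
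$$\mu[\theta g_1^2]\le\mu[\theta R(h^2)]=\mu[h^2R\theta]\le q^3\exp(2t_*\Lambda-q^{1/11})\|g\|^2\le\tfrac1{20}\|g\|^2,$$
since $t_*\Lambda=O(q^{1/12}\ln q)$. Also $\|g_2\|^2\le\langle g,(K_{\bar\alpha}/\Lambda)^jg\rangle$. Now use $g^2\le2g_1^2+2g_2^2$. ∎

The next lemma gives positive curvature for single-edge moves, up to a correction. For an integer $p\ge1$, let
$$\Gamma(f)=\sum_\alpha\big\langle L_\alpha f,(K_{\bar\alpha}/\Lambda)^pf\big\rangle=\sum_{e,\alpha}\big\langle D_{e,\alpha}f,(K_{\bar\alpha}/\Lambda)^pD_{e,\alpha}f\big\rangle\ge0 .$$

**Lemma 8.** *For all $f$, we have $\|Lf\|^2+8\Gamma(f)\ge\mathcal E(f)$.*

The correction is close to the cross term $\langle Lf,(K/\Lambda)^pf\rangle$.

**Lemma 9.** *For each $p$ there is a constant $C_p$ such that, for all $f$,*
$$\Big|\sum_\alpha\big\langle L_\alpha f,(K^p-K_{\bar\alpha}^p)f\big\rangle\Big|^2\le C_p\big(\|Lf\|^2+\mathcal E(f)\big)\cdot q\big\langle f,K(K+q)^{2p-2}f\big\rangle .$$

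Finally, path flips can be simulated by single-edge moves, except high in the spectrum of $K$.

**Lemma 10.** *There is an absolute integer $C_1\ge2$ such that, for all $f$,*
$$\langle f,Kf\rangle\le q^{C_1}\mathcal E(f)+\frac4\Lambda\|Kf\|^2 .$$
*Moreover, any two colorings are connected by a sequence of path flips.*

*Proof of Theorem 4.* Let $p=6C_1$ and
$$B=L+4(K/\Lambda)^p .$$
This operator is positive semidefinite. By Lemma 10, its kernel consists of the constants.

Write $Z=\|Lf\|^2+\mathcal E(f)$. Since $\Gamma\ge0$, Lemma 8 gives $\|Lf\|^2+8\Gamma(f)\ge Z/2$. By Lemma 9 and the AM–GM inequality, for an absolute constant $C_2$,
$$8\big\langle Lf,(K/\Lambda)^pf\big\rangle\ge8\Gamma(f)-\tfrac14Z-C_2\Lambda^{-2p}q\big\langle f,K(K+q)^{2p-2}f\big\rangle .$$
Expanding $\|Bf\|^2$ and using these two bounds leaves a term $Z/4\ge\mathcal E(f)/4$. Apply Lemma 10 to half of that term. We obtain
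$$\|Bf\|^2\ge\tfrac18\mathcal E(f)+\langle f,\psi(K)f\rangle,$$
where
$$\psi(x)=16\Big(\frac x\Lambda\Big)^{2p}+\frac{x}{8q^{C_1}}-\frac{C_2\,qx(x+q)^{2p-2}}{\Lambda^{2p}}-\frac{x^2}{2q^{C_1}\Lambda}.$$

We bound the two subtracted terms for $x\ge0$.

- If $x\ge C_3q$, for a large absolute constant $C_3$, the first is at most $8(x/\Lambda)^{2p}$. Otherwise it is $O(xq^{-1-p/6})$, which is at most $x/(32q^{C_1})$.
- If $x\le\Lambda/8$, the second is at most $x/(16q^{C_1})$. Otherwise it is at most $8(x/\Lambda)^{2p}$, because $\Lambda q^{-C_1}\to0$ as $q\to\infty$.

Hence $\psi(x)\ge x/(32q^{C_1})$. Since $K\preceq q^2/2$, we also have $4(K/\Lambda)^p\preceq q^pK$. It follows that $\|Bf\|^2\ge q^{-C_1-p-1}\langle f,Bf\rangle$. The Bochner criterion completes the proof. ∎

*Proof of Theorem 1.* Put
$$\Sigma=\mu\Big[\sum_\alpha\sum_P(f-f\circ\tau_P)^2\Big],$$
where $P$ ranges over the $\alpha$-paths. Each path is flipped with probability $1/(n\binom q2)$, so the Dirichlet form of the chain equals $\Sigma/(2n\binom q2)$. Single-edge recolorings are path flips, so $\mathcal E(f)\le\Sigma/2$. The Poincaré inequality on each cube gives $\langle f,Kf\rangle\le\Sigma/4$. Now apply Theorem 4. ∎

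### 3.2 The WSK dynamics: Proof of Theorem 2

The Dirichlet form of the WSK dynamics is at least $\langle f,Kf\rangle/\binom q2$. It therefore suffices to remove $\mathcal E$ from Theorem 4.

We use the detectability lemma of Anshu, Arad, and Vidick [AAV16]. Let $\Pi_1,\dots,\Pi_k$ be orthogonal projections, each commuting with all but at most $g$ of the others. Then $h=\Pi_k\cdots\Pi_1f$ satisfies
$$\sum_i\|(I-\Pi_i)h\|^2\le g^2\big(\|f\|^2-\|h\|^2\big).$$

Apply this to the projections $\Pi_{e,\alpha}=I-\frac12D_{e,\alpha}^*D_{e,\alpha}$, grouped by $\alpha$. Projections at disjoint edges commute, so we may take $g=q^3$. Those with the same $\alpha$ commute, and their product $\Pi_\alpha$ satisfies $I-\Pi_\alpha\preceq Q_\alpha$.

Let $\delta=\sum_\alpha\|Q_\alpha f\|$, so that $\delta^2\le q^2\langle f,Kf\rangle$. Each partial product of the $\Pi_\alpha$ moves $f$ by at most $\delta$. By Pythagoras, $\|f\|^2-\|h\|^2\le2q^2\delta^2$. Thus $\mathcal E(h)$, $\langle h,Kh\rangle$ and $\|f-h\|^2$ are all at most $q^{O(1)}\langle f,Kf\rangle$. Theorem 4 for $h$ gives
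$$\operatorname{Var}f\le2\operatorname{Var}h+2\|f-h\|^2\le q^{O(1)}\langle f,Kf\rangle .\qquad∎$$

### 3.3 Sampling and counting: Proof of Theorem 3

Find an initial coloring in time $O(n|E|)$ [MG92], and run the Kempe path dynamics for $T_{\rm rel}\ln(q^{|E|}/\varepsilon)$ steps. Every edge lies in $q-1$ two-colored components. So the path selected in a step has expected length at most $4|E|/(nq)\le2$, whatever the current coloring is. This gives the sampler.

For counting, add the edges one at a time. Adding $uv$ to a subgraph $G'$ multiplies the number of colorings by the mean of $|H_u\cap H_v|\in[0,q]$ under the uniform coloring of $G'$.

Apply Lemma 6 to $G'$ and average over the starting coloring. With probability at least $1/2$, either $H_u\cap H_v\ne\varnothing$, or one recoloring at $u$ makes this true. Each coloring arises from at most $q^2$ such recolorings. The mean is therefore at least $1/(2+2q^2)$, and polynomially many samples estimate it to relative error $\varepsilon/(2|E|)$. The product of these estimates is an FPRAS, as in [JVV86, Jer95]. ∎

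## 4 Restoring spare colors: Proof of Lemma 6

We extend the chain generated by $-K_{\bar\alpha}$ to marked colorings. Each pair $\beta\subseteq\mathcal C$ *rings* at rate one. At a ring, toss a fair coin for each $\beta$-path and for each vertex missing both colors of $\beta$. If a path's coin shows heads, flip the path and apply the transposition $\beta$ to $T_x$ at its two endpoints. If a vertex's coin shows heads, apply $\beta$ to its set $T_x$.

A uniformly random marking remains uniform given the coloring. So it suffices to show that, from any marked coloring, the state at time $t_*$ is good with probability at least $1-\exp(-q^{1/11})$. We use only the following facts about a ring.

- It affects only the edges and marks with colors in $\beta$.
- Every vertex $x$ with $T_x\cap\beta\neq\varnothing$ has a coin.
- Each coin belongs to at most two vertices.

Write $\mathcal D$ for the generator of the marked chain, and let $t_1=3\ln q/q$.

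### 4.1 Spreading the marks

Call the state *regular* if at least $s/2$ colors of $T_v$ are light, and any three distinct neighbors of $u$ have at most $\sqrt s$ marks in common.

**Claim 11.** *At any time $t'\ge t_1$, the state is regular with probability at least $1-e^{-\sqrt s/2}$.*

*Proof.* **Light colors.** Let
$$z(t)=s^{-1}e^{-q(t'-t)/3},\qquad W=\prod_{d\in T_v}(1+zX_d).$$
Only rings that meet $T_v$ change $W$.

Suppose that $\{d,d'\}$ rings with $d\in T_v$ and $d'\notin T_v$. At most one vertex shares the coin of $v$. So the color $d^*$ of the mark of $v$ afterwards satisfies $\mathbb E X_{d^*}\le(X_d+X_{d'})/2+1$. There are at least $2q/3$ choices of $d'$, and $\sum_{d'}X_{d'}\le qs$.

Suppose instead that both colors lie in $T_v$. Then $X_d+X_{d'}$ is conserved, so $W$ grows by a factor of at most
$$1+\frac{z^2(X_d-X_{d'})^2}{4(1+zX_d)(1+zX_{d'})}\le1+\frac{zq}4 .$$
There are at most $s^2/2$ such pairs. Altogether,
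$$\frac{\mathcal DW}{W}\le-\frac q3\sum_{d\in T_v}\frac{zX_d}{1+zX_d}+zqs^2 .$$

The first term cancels $\partial_tW/W$. Since $W\le e$ at time $0$, integration gives $\mathbb EW\le e^{3s+1}$ at time $t'$. If more than $s/2$ colors of $T_v$ are not light, then $W\ge\kappa^{s/2}=e^{5s}$. This has probability at most $e^{-s}$.

**Triples.** Fix three distinct vertices, and let $I$ be the number of marks common to all three. Now put $z(t)=e^{-q(t'-t)/3}$ and $W=(1+z)^I$.

Suppose a common mark rings with a color marked at none of the three vertices. They have at least two distinct coins, so $I$ drops by one with probability at least $1/2$. There are at least $2qI/3$ such pairs.

A ring can increase $I$ only if both its colors are marked at one or more of the three vertices, and then only by one. There are at most $9s^2/2$ such pairs. Hence
$$\frac{\mathcal DW}{W}\le-\frac q3\cdot\frac{Iz}{1+z}+\frac92s^2z .$$
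As before, $\mathbb E\,2^I\le\exp(1+14s^2/q)=O(1)$ at time $t'$. Markov's inequality and a union bound over at most $q^3$ triples finish the proof. ∎

### 4.2 Creating links

Call $(c,d)$ a *candidate* if $c\in T_u$, the color $d\in T_v\setminus\{c\}$ is light, and one of the following holds:

- $d\in H_u$;
- the edge $uw$ of color $d$ has $c\in T_w$.

A candidate remains one until a ring involves $c$ or $d$. It is a link unless $c$ or $d$ is missing at both $u$ and $v$.

Let $y=\lceil s^{4/5}\rceil$. From time $t_1$ on we maintain a set of candidates, called *tokens*, which starts empty. Let $M$ be the number of tokens. Let $A$ be the set of light colors in $T_v$ that are the second coordinate of fewer than $y$ tokens.

For $c'\in\mathcal C$, consider those $d\in A$ for which either $d\in H_u$, or the edge $uw$ of color $d$ has $c'\in T_w$. Let $J(c')$ consist of the $y$ smallest of them, or of all of them if there are fewer.

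When $\beta$ rings, we update the tokens as follows.

1. Delete every token that involves a color of $\beta$.
2. Suppose $\beta=\{c,c'\}$ with $c\in T_u$ and $c'\notin T_u$. Let $c^*\in\beta$ be the mark of $u$ after the ring. Add every candidate $(c^*,d)$ with $d\in J(c')\setminus\beta$, where $J(c')$ is computed before the ring.

Each color occurs at most $y$ times in each coordinate. So a ring deletes at most $4y$ tokens and adds at most $y$. The total deletion rate is at most $2qM$. Also,
$$M\ge100\kappa s+6y\quad\text{implies that the state is good.} \tag{2}$$

Put $M_0=s^3/(192q)$, which is $O(s)$.

**Claim 12.** *If the state is regular and $M\le M_0$, then tokens are added at total rate at least $s^3/12$.*

*Proof.* We have $|A|\ge s/2-M_0/y\ge s/3$. We first show that
$$\sum_{c'\in\mathcal C}|J(c')|\ge s^2/5. \tag{3}$$
If at least $y$ colors of $A$ are missing at $u$, then the sum equals $(q-2)y\ge s^2$.

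Otherwise at least $s/4$ colors of $A$ appear at $u$. Since $G$ is simple, they lead to distinct neighbors. Let $Y_{c'}$ be the number of these neighbors with $c'\in T_w$. Then $\sum Y_{c'}\ge s^2/4$, and regularity gives
$$\sum_{c'}Y_{c'}(Y_{c'}-1)(Y_{c'}-2)\le s^{7/2}.$$
The terms with $Y_{c'}>y$ thus contribute $O(s^{7/2}/y^2)=O(s^{19/10})$ to $\sum Y_{c'}$. Since $|J(c')|\ge\min(Y_{c'},y)$, this proves (3).

Now consider a ring $\{c,c'\}$ as in step 2. At most two elements of $J(c')$ lie in $\beta$, and at most one leads to a neighbor that shares the coin of $u$. Each remaining element gives a token with probability at least $1/2$. Summing over $c\in T_u$ and $c'\notin T_u$, the rate is at least
$$\frac s2\Big(\frac{s^2}5-sy-3q\Big)\ge\frac{s^3}{12}.\qquad∎$$

Let $\lambda=1/(4y)$, $W=e^{-\lambda M}$, and $N=\lambda M_0=\Theta(q^{1/10})$. For $x,x'\in[0,1]$ we have $e^{x-x'}-1\le2x-x'/2$. So $\mathcal DW\le4q\lambda MW$ in every state. In the situation of Claim 12,
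$$\mathcal DW\le\lambda W\big(4qM-s^3/24\big)\le-4qNW .$$
If $M>M_0$, then $\lambda MW\le Ne^{-N}$ and $W\le e^{-N}$. Combining the cases,
$$\mathcal DW\le-4qNW+8qN\big(e^{-N}+\mathbf 1[\text{not regular}]\big).$$

By Claim 11, the indicator has mean at most $e^{-N}$ at every time after $t_1$. Integrating from $t_1$ to $t_*=t_1+1/q$ gives $\mathbb EW\le5e^{-N}$. Therefore
$$\Pr[M\le M_0/2]\le5e^{-N/2}\le\exp(-q^{1/11}).$$
Finally, $M_0/2\ge10^{10}s/384\ge100\kappa s+6y$, so (2) proves Lemma 6. ∎

## 5 Curvature of single-edge moves: Proof of Lemma 8

Write $g_{e,\alpha}=D_{e,\alpha}f$, and let $r_{e,\alpha}$ be the number of spare colors of $e$ outside $\alpha$.

### 5.1 The Bochner expansion

We follow [Haq26]. A *move* at $\sigma$ is a pair $m=(e,c)$ with $c$ spare for $e$. Its color pair is $\{\sigma(e),c\}$. Put $\nabla_m=f(\sigma^{e\leftarrow c})-f(\sigma)$. Then $Lf=-\sum_m\nabla_m$ and $\mu[\sum_m\nabla_m^2]=2\mathcal E(f)$. The ordered pairs $(m,m')$ in the expansion of $\|Lf\|^2$ are of three kinds.

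**Moves on the same edge.** Fix the colors off $e$, and suppose that $k$ colors are allowed at $e$. The moves at $e$ act as the Laplacian of a $k$-clique, whose square is $k$ times itself. On the support of $g_{e,\alpha}$ we have $k=r_{e,\alpha}+2$. These pairs therefore contribute $\sum_{e,\alpha}\mu[(r_{e,\alpha}+2)g_{e,\alpha}^2]$.

**Moves giving the same color to adjacent edges.** Two distinct edges share at most one vertex. So these pairs contribute
$$\mu\Big[\sum_{x\in V}\sum_c\Big(\Big(\sum_{e\ni x}\nabla_{(e,c)}\Big)^2-\sum_{e\ni x}\nabla_{(e,c)}^2\Big)\Big]\ge-4\mathcal E(f),$$
where the sums include only valid moves.

**All other pairs.** Here the two moves commute and span a square of proper colorings. Its four corners together contribute $(f_{00}-f_{01}-f_{10}+f_{11})^2/|\Omega|\ge0$. The squares whose moves have disjoint color pairs contribute
$$\mathcal H_0=\sum_\alpha\langle L_\alpha f,L_{\bar\alpha}f\rangle=\sum_{e,\alpha}\langle g_{e,\alpha},L_{\bar\alpha}g_{e,\alpha}\rangle .$$
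Let $\mathcal H_2\ge0$ be the contribution of the squares whose moves have equal color pairs.

Discarding the remaining squares, we get
$$\|Lf\|^2\ge\mathcal H_0+\mathcal H_2+\sum_{e,\alpha}\mu\big[(r_{e,\alpha}-2)g_{e,\alpha}^2\big]. \tag{4}$$

We record a consequence for Section 6. Distinct moves with the same color pair act on disjoint edges, so
$$\sum_\alpha\|L_\alpha f\|^2=2\mathcal E(f)+\mathcal H_2 .$$
Also,
$$\sum_a\|L_af\|^2=\|Lf\|^2+\sum_\alpha\|L_\alpha f\|^2-\mathcal H_0 .$$
By (4), $\mathcal H_2\le\|Lf\|^2+2\mathcal E(f)$. Hence
$$\sum_a\|L_af\|^2+\sum_\alpha\|L_\alpha f\|^2\le8\big(\|Lf\|^2+\mathcal E(f)\big). \tag{5}$$

### 5.2 Edges with few spare colors

Fix $e=uv$ and $\alpha$, and drop the subscripts from $g$, $r$ and $\theta$. Let $\nu$ be the law of $(\sigma,T)$, where $\sigma\sim\mu$ and $T$ is a uniformly random marking.

Each link $(c,d)$ defines a move on marked colorings: recolor $uw$ from $d$ to $c$, and replace $c$ by $d$ in $T_u$ and $T_w$. The two states have equal $\nu$-probability, and $r$ increases by one.

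A given state is the target of at most $4(\kappa s+1)\le5\kappa s$ such moves from states with $r\le3$. Indeed, $d$ is one of at most four spare colors of the target. Since $d$ was light, $w$ is one of at most $\kappa s+1$ neighbors at which $d$ is now marked. The color $c$ is then the current color of $uw$.

Sum the inequality $g(\sigma)^2\le2(g(\sigma)-g(\sigma'))^2+2g(\sigma')^2$ over the links of all good states with $r\le3$, where $\sigma'$ is the target. This gives
$$100\kappa s\;\nu\big[g^2\mathbf 1[\text{good},\,r\le3]\big]\le4\langle g,L_{\bar\alpha}g\rangle+10\kappa s\|g\|^2 .$$
Consequently,
$$\mu\big[g^2\mathbf 1[r\le3]\big]\le\mu[\theta g^2]+\tfrac1{10}\|g\|^2+\tfrac14\langle g,L_{\bar\alpha}g\rangle .$$
Now use $r-2\ge2-4\cdot\mathbf 1[r\le3]$, and bound $\mu[\theta g^2]$ by Lemmas 6 and 7 with $j=p$. We obtain
$$\mu[(r-2)g^2]+\langle g,L_{\bar\alpha}g\rangle\ge\tfrac65\|g\|^2-8\big\langle g,(K_{\bar\alpha}/\Lambda)^pg\big\rangle .$$
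Summing over $e$ and $\alpha$ and applying (4) proves Lemma 8. ∎

## 6 Commuting with powers of $K$: Proof of Lemma 9

Put $\|g\|_j=\|(K+q)^jg\|$, so that $q\|g\|_j\le\|g\|_{j+1}$. In this section, $\lesssim$ hides factors depending only on $p$, and all indices $j$ are at most $p$.

**Claim 13.** *For all $g$,*
$$\|Q_\beta g\|_j\lesssim\|g\|_j\qquad\text{and}\qquad S_j(g):=\sum_\beta\|Q_\beta g\|_j^2\lesssim\langle g,K(K+q)^{2j}g\rangle .$$

*Proof.* Both bounds hold for $j=0$. Let $U_\beta$ be the sum of the fewer than $2q$ projections $Q_{\beta'}$ with $|\beta\cap\beta'|=1$. All other terms of $K$ commute with $Q_\beta$, so
$$(K+q)Q_\beta=Q_\beta(K+q)+U_\beta Q_\beta-Q_\beta U_\beta .$$
By the first bound for $j-1$,
$$\|Q_\beta g\|_j\lesssim\|Q_\beta(K+q)g\|_{j-1}+q\|Q_\beta g\|_{j-1}+\sum_{\beta':\,|\beta\cap\beta'|=1}\|Q_{\beta'}g\|_{j-1}.$$
The right side is $\lesssim\|g\|_j$, which proves the first bound for $j$. Squaring and summing over $\beta$ gives
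$$S_j(g)\lesssim S_{j-1}((K+q)g)+q^2S_{j-1}(g),$$
and the second bound follows by induction. ∎

For $\alpha=\{a,b\}$ we have $K_{\bar\alpha}=K-K_a-K_b+Q_\alpha$. By Claim 13, each of these four *letters* $O$ satisfies $\|Og\|_j\lesssim\|g\|_{j+1}$. By Cauchy–Schwarz,
$$\sum_a\|K_ag\|_j^2\le2qS_j(g)\lesssim q\langle g,K(K+q)^{2j}g\rangle\le\|g\|_{j+1}^2. \tag{6}$$

Write $\mathcal P=q\langle f,K(K+q)^{2p-2}f\rangle$. The difference $K_{\bar\alpha}^p-K^p$ is a signed sum of $4^p-1$ words of length $p$, each containing a letter other than $K$. We treat these words in two groups.

**Words involving one color.** Let $W_a$ be a word in $K$ and $K_a$ only. Its counterpart $W_b$ occurs with the same sign, and
$$\sum_{\alpha=\{a,b\}}\langle L_\alpha f,(W_a+W_b)f\rangle=\sum_a\langle L_af,W_af\rangle .$$
Write $W_a=W'K_aK^i$, where $W'$ has length $p-1-i$. By (6),
$$\sum_a\|W_af\|^2\lesssim\sum_a\|K_aK^if\|_{p-1-i}^2\lesssim\mathcal P .$$

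**Words involving both colors.** Let $W_\alpha$ be any other word. We show that $\sum_\alpha\|W_\alpha f\|^2\lesssim\mathcal P$. If its rightmost letter other than $K$ is $Q_\alpha$, this follows directly from Claim 13.

Otherwise, by symmetry, we can write $W_\alpha=W'\,O\,W''K_bK^i$, where $O\in\{K_a,Q_\alpha\}$ and $W''$ is a word in $K$ and $K_b$. Let $j$ be the length of $W'$. The function $h_b=W''K_bK^if$ does not depend on $a$. By (6) or Claim 13,
$$\sum_{a\ne b}\|W'Oh_b\|^2\lesssim\sum_{a\ne b}\|Oh_b\|_j^2\lesssim\|h_b\|_{j+1}^2\lesssim\|K_bK^if\|_{p-1-i}^2 .$$
Summing over $b$ and using (6) again gives $\lesssim\mathcal P$.

Cauchy–Schwarz and (5), applied to each word, complete the proof of Lemma 9. ∎

## 7 Canonical paths for Kempe flips: Proof of Lemma 10

### 7.1 Parking an edge

Fix $\alpha$ and an edge $e=uv$. A *parking option* for $e$ is one of the following:

- a color $d\in\mathcal C$ that is missing at both $u$ and $v$;
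- a pair of colors $c,d\in\mathcal C$ such that $d\in H_v$, some *helper* edge $uw$ has color $d$, and $c$ is missing at both $u$ and $w$.

To *park* an $\alpha$-colored edge $e$, recolor the helper with $c$, if there is one, and then recolor $e$ with $d$.

Call $e$ *flexible* if it has three parking options with pairwise disjoint color sets. This property depends only on the color classes in $\mathcal C$, so it is constant on $\alpha$-cubes. We make all choices of options as functions of these classes and of the path being treated.

If some marking is good, then $e$ is flexible. This is clear if $r\ge4$. Otherwise there are more than $4s$ links, and each color lies in at most $s$ of them. So Lemma 6 also bounds the indicator that $e$ is not flexible.

**Connectivity.** Mohar [Moh07] proved that any two $q$-edge-colorings of a simple graph are connected by flips of paths and cycles when $q\ge\chi'(G)+2$. By Vizing's theorem, this applies here.

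It remains to simulate the flip of an $\alpha$-colored cycle. Choose an edge $e$ on the cycle. By Lemma 6, some sequence of path flips within $\mathcal C$ makes $e$ flexible. Park $e$, flip the rest of the cycle, which is now a path, and give $e$ its flipped color. Then restore the helper and undo the flips within $\mathcal C$.

### 7.2 Fourier weights

Fix $\alpha$. For a set $S$ of $\alpha$-paths, let $f_S$ be the Fourier component of $f$ on each $\alpha$-cube that is odd under the flips of the paths in $S$ and even under all other flips. It is zero on cubes where some member of $S$ is not an $\alpha$-path.

The maps $f\mapsto f_S$ are mutually orthogonal projections that commute with $K_{\bar\alpha}$. Moreover, $Q_\alpha f=\sum_{S\ne\varnothing}f_S$, and each $f_S^2$ is constant on cubes. For a path $P$, put
$$F_P=\sum_{S\ni P}\frac{f_S}{\sqrt{|S|}},\qquad\rho_P=\sum_{S\ni P}\frac{f_S^2}{|S|}.$$
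Then $\rho_P$ is the average of $F_P^2$ over the cube, and
$$\sum_P\|F_P\|^2=\|Q_\alpha f\|^2,\qquad\sum_P\langle F_P,K_{\bar\alpha}F_P\rangle=\langle Q_\alpha f,K_{\bar\alpha}Q_\alpha f\rangle .$$

Call $P$ *short* if it has at most $q^3$ edges, and *long* otherwise. A short path is *usable* if all its edges are flexible. A long path is *usable* if at least half of its interior edges are flexible. Let $\chi_P$ be the indicator that $P$ is usable.

The function $1-\chi_P$ satisfies the hypothesis of Lemma 7. For short paths this follows from Lemma 6 by a union bound, and for long paths by Markov's inequality. Applying Lemma 7 to each $F_P$ with $j=1$ gives
$$\tfrac9{10}\|Q_\alpha f\|^2\le\sum_P\mu[\chi_P\rho_P]+\frac2\Lambda\langle Q_\alpha f,K_{\bar\alpha}Q_\alpha f\rangle. \tag{7}$$

### 7.3 Short paths

Let $P=(e_1,\dots,e_\ell)$ be a short usable $\alpha$-path of $\sigma$. Choose parking options for its edges so that consecutive edges use disjoint color sets. This can be done greedily, since an option has at most two colors.

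To *unpark* an edge, give it its color in $\tau_P\sigma$ and restore its helper. We go from $\sigma$ to $\tau_P\sigma$ as follows.

1. Park $e_1$.
2. For $i=1,\dots,\ell-1$, park $e_{i+1}$ and then unpark $e_i$.
3. Unpark $e_\ell$.

At most two options are in use at any time, and their color sets are disjoint. When $e_i$ is unparked, $e_{i-1}$ has already been flipped and $e_{i+1}$ is parked, if these edges exist. So this is a sequence of at most $4q^3$ valid single-edge moves.

We now bound the congestion. Let $\sigma_i$ be $\sigma$ with the colors on $e_1,\dots,e_{i-1}$ interchanged. Every move recolors one of $e_i$, $e_{i+1}$ and their helpers, for some $i$. It starts from a coloring that agrees with $\sigma_i$ off these at most four edges.

These edges are within distance three of one another in the line graph. So, given the move, there are $q^{O(1)}$ ways to specify them, their colors in $\sigma_i$, and the direction in which $P$ traverses $e_i$. These data determine $\sigma_i$. Following the alternating paths from both ends of $e_i$ then recovers $P$ and $\sigma$.

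Since $\rho_P$ is at most the cube average of $(f-f\circ\tau_P)^2$, Cauchy–Schwarz gives
$$\sum_{P\text{ short}}\mu[\chi_P\rho_P]\le q^{O(1)}\mathcal E(f). \tag{8}$$

### 7.4 Long paths

Let $P$ be a long usable $\alpha$-path of $\sigma$, and let $e$ be a flexible interior edge of $P$. Parking $e$ gives a coloring $\sigma'$ in which $P$ is split into two $\alpha$-paths $P'$ and $P''$. The same parking option works throughout the cube of $\sigma$. On that cube, define $h(\sigma)=f(\sigma')$.

Flipping $P$ in $\sigma$ corresponds to flipping both $P'$ and $P''$ in $\sigma'$. Hence, for $S\ni P$,
$$h_S(\sigma)=f_{S-P+P'}(\sigma')+f_{S-P+P''}(\sigma').$$
The three index sets have the same size. Writing $f_S=(f-h)_S+h_S$ and using Parseval's identity, we get
$$\rho_P(\sigma)\le2\operatorname*{avg}_{\text{cube}}(f-h)^2+4\rho_{P'}(\sigma')+4\rho_{P''}(\sigma').$$

Average this over the at least $q^3/3$ choices of $e$, and sum over $\sigma$ and $P$. A coloring $\sigma'$ together with one of its $\alpha$-paths arises from at most $4q^2$ triples $(\sigma,P,e)$. Indeed, $e$ is incident to an end of that path, and only the helper remains to be specified.

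The difference $f(\sigma)-f(\sigma')$ is a sum over at most two single-edge moves, and each move is used by $q^{O(1)}$ triples. Therefore
$$\sum_{P\text{ long}}\mu[\chi_P\rho_P]\le q^{O(1)}\mathcal E(f)+\frac{48}q\|Q_\alpha f\|^2. \tag{9}$$

Combining (7), (8) and (9),
$$\|Q_\alpha f\|^2\le q^{O(1)}\mathcal E(f)+\frac3\Lambda\langle Q_\alpha f,K_{\bar\alpha}Q_\alpha f\rangle .$$
Sum over $\alpha$ and apply (1). Moving the term $\frac3\Lambda\langle f,Kf\rangle$ to the left side proves Lemma 10. ∎

## 8 Open problems

1. Is there a polynomial-time sampler for all simple graphs when $q=\Delta+1$, or at least when $q=\Delta+O(1)$? Our positive curvature comes from spare colors, so going below $\sqrt\Delta$ appears to need curvature from longer paths.
2. For bounded $\Delta$, does the Kempe path dynamics mix in $O(n\log n)$ steps under the hypothesis of Theorem 1? Our spectral gap gives $O(n^2)$.
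3. What is the right dependence on $q$ in Theorem 2? The exponent from our proof is large.
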